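\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exmple}[thrm]{Example}
\newtheorem{rmk}[thrm]{Remark}
\newtheorem{constr}[thrm]{Construction}
\newtheorem{conv}[thrm]{Convention}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\lin}{\mathrm{lin}}

\begin{document}

\title{The number of subvarieties of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an asymptotic formula for the number of subvarieties of projective space over a number field which have a fixed positive dimension, a fixed degree, and bounded height. Almost all of them are hypersurfaces in a linear space or unions of conjugate linear spaces. We also count the rational points of bounded height on the Chow variety.
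\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field. The height $H_K(Z)$ of a subvariety $Z \subset \PP^n_K$ is the multiplicative height, relative to $K$, of its Chow form. Fix integers $k$ and $d$, and let $\cN(B)$ be the number of integral closed subschemes $Z \subset \PP^n_K$ of dimension $k$ and degree $d$ with $H_K(Z) \leq B$. This number is finite by Northcott's theorem. Our goal is to determine how it grows with $B$.

For $k=0$ this problem has a long history. \cite{schanuel} counts rational points, and \cite{schmidt93} takes up the problem for points of higher degree. Asymptotic formulas in various ranges of $n$ and $d$ are found in \cite{schmidt95}, \cite{gao}, \cite{mv}, \cite{widmer09} and \cite{guignard}.

Much less is known in positive dimension. Linear spaces are counted in \cite{schmidt68} over $\QQ$ and in \cite{thunder} over any number field: for $d=1$ we have
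\begin{equation} \label{thundereq}
\cN(B) \sim a_K B^{n+1}
\end{equation}
for a positive constant $a_K = a_K(n,k)$. Hypersurfaces are the points of a projective space, so they are governed by a form of Schanuel's theorem. For arbitrary cycles, \cite{moriwaki} proves a very general upper bound which here reads $\cN(B) \ll B^C$. One can take $C$ to be one more than the dimension of the Chow variety, which is computed in \cite{eh}, \cite{azcue} and \cite{lehmann}. As far as we know, the order of magnitude of $\cN(B)$ has not been determined even for curves of degree $d \geq 3$ in $\PP^3$.

We solve the problem in every positive dimension and every degree. Set
\begin{equation*}
\rho = \rho(d) = \binom{d+k+1}{k+1}.
\end{equation*}

\begin{thrm} \label{mainthrm}
Suppose that $1 \leq k < n$ and $d \geq 2$. There are positive constants $c_{\hyp}$, $c_{\lin}$ and $\delta$ such that, as $B \to \infty$,
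\begin{equation*}
\cN(B) = \begin{cases}
c_{\hyp} B^{\rho} + O(B^{\rho-\delta}) & \text{if } n+1 < \rho, \\
(c_{\hyp} + c_{\lin} + o(1)) B^{\rho} & \text{if } n+1 = \rho, \\
(c_{\lin} + o(1)) B^{n+1} & \text{if } n+1 > \rho.
\end{cases}
\end{equation*}
If $n+1 \leq \rho$, the number of these subvarieties which are geometrically integral is $c_{\hyp} B^{\rho} + O(B^{\rho-\delta})$.
\end{thrm}

The term $c_{\hyp}B^{\rho}$ comes from hypersurfaces in $(k+1)$-planes, and $c_{\hyp}$ is an explicit multiple of a value of the height zeta function of a Grassmannian. The term $c_{\lin}B^{n+1}$ comes from unions of $d$ conjugate $k$-planes, and $c_{\lin}$ is a sum over the extensions of $K$ of degree $d$. The constants are given in \eqref{clin} and \eqref{chyp}. Most of the work lies in showing that nothing else contributes.

\begin{thrm} \label{restthrm}
Suppose that $1 \leq k < n$ and $d \geq 2$. There is a $\delta>0$ such that all but $O(B^{\max\{\rho,n+1\}-\delta})$ of the subvarieties counted by $\cN(B)$ either lie in a $(k+1)$-plane or become a union of $k$-planes over $\overline{K}$.
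\end{thrm}

\begin{exmple}
For every $d \geq 2$, the number of geometrically integral curves of degree $d$ in $\PP^3_K$ of height at most $B$ is asymptotic to a constant times $B^{(d+1)(d+2)/2}$. Almost all of them are plane curves. For $d=3$ the plane cubics and the twisted cubics both form families of dimension $12$, but the twisted cubics have density zero.
\end{exmple}

\begin{exmple}
Consider curves of degree $2$ in $\PP^n_K$. Almost all of them are smooth conics if $n \leq 4$, and almost all are pairs of conjugate lines if $n \geq 6$. In $\PP^5_K$ each kind has positive density.
\end{exmple}

By allowing reducible cycles we obtain a count of all the $K$-points of the Chow variety.

\begin{thrm} \label{chowthrm}
Suppose that $1 \leq k < n$ and $d \geq 2$. The number of effective $k$-cycles of degree $d$ on $\PP^n_K$ with height at most $B$ is $c_{\hyp}B^{\rho} + O(B^{\rho-\delta})$ if $n+1<\rho$. If $n+1 \geq \rho$, it is asymptotic to
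\begin{equation*}
\frac{a_K^d \, (n+1)^{d-1}}{d! \, (d-1)!} \, B^{n+1} (\log B)^{d-1}.
\end{equation*}
\end{thrm}

The components of the Chow variety are not classified, so we cannot count on them one at a time. Instead we fix the linear span of $Z$ and project $Z$ onto a hypersurface $X \subset \PP^{k+1}$. Two estimates are then needed.

The first compares what is gained and lost by projecting. If $Z$ does not lie in a $(k+1)$-plane then $X$ is singular, so its equation lies in a locus of positive codimension. On the other hand, many subvarieties project to the same $X$. We control them by their linear sections, using the restriction argument of \cite[Lemma 4.4]{lehmann}. The gain exceeds the loss except for twisted cubics, which we treat directly.

The second estimate allows us to sum over the span. There are about $T^{n+1}$ linear spaces of height at most $T$, so the count must decay at the right rate as the span becomes more complicated. We arrange this by adapting the projection to the successive minima of the span. The span of a geometric component of $Z$ need not be defined over $K$, so we must also control the dependence on the ground field.

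\begin{rmk}
When $n+1>\rho$, we show that there are $O(B^{n+1-\delta})$ geometrically integral subvarieties, but we do not determine their order of magnitude. The hypothesis $k \geq 1$ cannot be dropped from Theorem \ref{mainthrm}: \cite{schmidt95} finds an extra factor of $\log B$ for quadratic points in $\PP^2_{\QQ}$.
\end{rmk}

\subsection{Organization}

Section \ref{prelimsec} fixes our heights and collects some lattice point estimates. In Section \ref{subspacesec} we count linear spaces over a varying field. Section \ref{geomsec} contains the geometry of projections, and Section \ref{spansec} uses it to bound the number of subvarieties with a given span. The main theorems are proved in Section \ref{countsec}.

\section{Preliminaries} \label{prelimsec}

Throughout, $K$, $n$, $k \geq 1$ and $d \geq 2$ are fixed and $B \geq 2$. All number fields lie in $\overline{K}$ and contain $K$. We write $D_L$ for the absolute value of the discriminant of $L$. For a place $v$ of $L$, the absolute value $|\cdot|_v$ extends a standard absolute value of $\QQ$, and $g_v = [L_v:\QQ_v]$.

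\begin{conv}
A quantity is bounded if it is bounded in terms of $K,n,k,d$. The number fields we consider have bounded degree and the vector spaces have bounded dimension. Implied constants depend only on $K,n,k,d$ and on an arbitrarily small $\epsilon>0$. The letter $\delta$ denotes a small positive constant depending only on $K,n,k,d$, which may decrease from line to line. The symbol $\ll_v$ means $\leq$ if $v$ is finite and $\ll$ if $v$ is infinite.
\end{conv}

We will often use the fact that a non-zero polynomial of bounded degree is non-zero at some point with bounded integer coordinates.

\subsection{Heights}

Give $L_v^N$ the maximum norm if $v$ is finite and the Euclidean norm if $v$ is infinite. Subspaces, their duals, and exterior powers carry the induced norms. A subspace $W \subset L^N$ with basis $w_1,\ldots,w_u$ has height
\begin{equation*}
H_L(W) = \prod_v \| w_1 \wedge \cdots \wedge w_u \|_v^{g_v}.
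\end{equation*}
We write $\PP(W) \subset \PP^{N-1}_L$ for the corresponding linear space.

Let $Z$ be an effective $k$-cycle of degree $d$ on $\PP^{N-1}_L$. Its Chow form $\Phi(\xi_0,\ldots,\xi_k)$ is a polynomial in $k+1$ linear forms, well defined up to a scalar. It satisfies $\Phi(A\xi) = (\det A)^d \Phi(\xi)$ for every $(k+1)\times(k+1)$ matrix $A$. For finite $v$, let $M_v(\Phi)$ be the largest absolute value of a coefficient of $\Phi$. For infinite $v$, set
\begin{equation*}
\log M_v(\Phi) = \int \log \frac{|\Phi(\xi_0,\ldots,\xi_k)|_v}{|\det (\xi_{ij})_{0 \leq i,j \leq k}|^d},
\end{equation*}
where we integrate against the standard Gaussian measure on $(\CC^N)^{k+1}$.

\begin{defn}
The height of $Z$ is $H_L(Z) = \prod_v M_v(\Phi)^{g_v}$.
\end{defn}

Up to normalization this is the height of \cite{philippon} and \cite{bgs}. It is at least $1$, it is multiplicative in $Z$ and Galois invariant, and $H_F = H_L^{[F:L]}$ for an extension $F/L$. It is unchanged by a coordinate embedding of projective spaces, and $H_L(\PP(W)) = H_L(W)$.

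At an infinite place $M_v(\Phi)$ is comparable to the largest coefficient of $\Phi$. Furthermore, if $Z \subset \PP(W)$ then $\Phi$ depends only on the restrictions of the $\xi_i$ to $W$, and every linear form on $W \otimes L_v$ extends to $L_v^N$ with the same norm. This gives:

\begin{lem} \label{substlem}
Suppose that $Z \subset \PP(W)$ and that $x_1,\ldots,x_m \in W^{\vee} \otimes L_v$ satisfy $\|x_j\|_v \ll_v 1$. Then the coefficients of $\Phi(\sum_j t_{0j}x_j,\ldots,\sum_j t_{kj}x_j)$, as a polynomial in the $t_{ij}$, have absolute value $\ll_v M_v(\Phi)$.
\end{lem}

We will use \eqref{thundereq} over extensions $L$ of $K$, with constant $a_L$. It also shows that $K^N$ has $O(T^N)$ subspaces of height at most $T$. Finally we need a uniform version of Schanuel's theorem. Let $S_K$ be the constant such that $\PP^{\rho-1}(K)$ has asymptotically $S_K B^{\rho}$ points $x$ with $\prod_v \max_i |x_i|_v^{g_v} \leq B$. The next statement is a special case of the result cited.

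\begin{thrm}[\cite{widmer09}, Theorem 3.1] \label{widmerthrm}
For each place $v$ of $K$ let $N_v$ be a continuous function on $K_v^{\rho}$ with $N_v(tx) = |t|_v N_v(x)$ and $\max_i |x_i|_v \ll_v N_v(x)$. For finite $v$, assume that $N_v$ is the maximum norm in some basis, and that this is the standard basis for almost all $v$. For infinite $v$, assume that $\{N_v=1\}$ is covered by boundedly many images of $[0,1]^{g_v\rho-1}$ under maps with Lipschitz constant $A \geq 1$. Then the number of $x \in \PP^{\rho-1}(K)$ with $\prod_v N_v(x)^{g_v} \leq B$ is
\begin{equation*}
S_K \prod_v \frac{\operatorname{vol}\{N_v \leq 1\}}{\operatorname{vol}\{\max_i |x_i|_v \leq 1\}} \cdot B^{\rho} + O\big(A^{O(1)} B^{\rho - 1/[K:\QQ]}\big).
\end{equation*}
\end{thrm}

\subsection{Number fields}

As in \cite{widmer09}, we measure a field by its smallest generator. Set
\begin{equation*}
\Delta_L = \min \{ H_L(1:\alpha) \mid L = K(\alpha) \}.
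\end{equation*}
We have $D_L \ll \Delta_L^{O(1)}$ by \cite[Theorem 2]{silverman}, so a factor $D_L^{\epsilon}$ may always be replaced by $\Delta_L^{\epsilon}$. Let $K(W)$ denote the field of definition of a subspace $W$. If $K(W)=L$, then a bounded integer combination of the Pl\"ucker coordinates of $W$, divided by one of them, generates $L$. Thus
\begin{equation} \label{deltaeq}
\Delta_L \ll H_L(W) \qquad \text{if } K(W)=L.
\end{equation}

\begin{lem} \label{fieldlem}
Set $\nu(2)=2$ and $\nu(e)=e+1$ for $e \geq 3$. There are $O(T^{\nu(e)})$ extensions $L/K$ of degree $e$ with $\Delta_L \leq T$.
\end{lem}

\begin{proof}
The minimal polynomial of a smallest generator is a point of $\PP^e(K)$ of height $O(T)$, and there are $O(T^{e+1})$ such points. When $e=2$, scale this polynomial so that its coefficients are algebraic integers whose conjugates are $O(T^{1/[K:\QQ]})$. Its discriminant then has $O(T^2)$ possible values, and it determines $L$.
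\end{proof}

\subsection{Boxes}

\begin{defn}
A box of $L$ is a family $b=(b_v)$ of positive real numbers, almost all equal to $1$. Its norm is $|b| = \prod_v b_v^{g_v}$. We say that $x \in L$ lies in $b$ if $|x|_v \leq b_v$ for all $v$. The box is standard if $b_v \geq 1$ for all $v$, $b_v \in |L_v^{\times}|_v$ for finite $v$, and $b_v$ is a power of $2$ for infinite $v$.
\end{defn}

The finite part of a standard box is the same thing as an integral ideal, of norm $\prod_{v \nmid \infty} b_v^{g_v}$. The use of successive minima in part (2) below follows \cite{gao} and \cite{widmer10}.

\begin{lem} \label{boxlem}
Let $b$ be a box of $L$ with $|b| \geq 1$, and set $g=[L:\QQ]$.
\begin{enumerate}
\item If $V \subset L$ is a $\QQ$-subspace, then $O(|b|^{(\dim V)/g})$ elements of any coset of $V$ lie in $b$. In particular $O(|b|)$ elements of $L$ lie in $b$.
\item The number of elements of $L$ in $b$ is $O(|b| \min\{|b|,\Delta_L\}^{-1/2})$.
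\item There are $O(D_L^{\epsilon} T)$ standard boxes of norm at most $T$.
\end{enumerate}
\end{lem}

\begin{proof}
The conditions at the finite places define a lattice $I \subset L \otimes \mathbb{R}$. Give this space the norm $\max_{v \mid \infty} |x|_v/b_v$. By the product formula, non-zero elements of $I$ have norm at least $|b|^{-1/g}$. Part (1) follows by packing balls in a translate of $V \otimes \mathbb{R}$.

For (2), let $\mu_1 \leq \cdots \leq \mu_g$ be the successive minima of $I$, attained by $x_1,\ldots,x_g$, and set $j = \lfloor g/2 \rfloor+1$. The $\QQ$-span of the $x_i/x_1$ with $i \leq j$ lies in no proper subfield of $L$. Thus some bounded integer combination of them generates $L$, and so $\Delta_L \ll |b| \mu_j^g$. The number of lattice points in the unit ball is $O(\prod_i \max\{1,\mu_i^{-1}\})$. Every factor is at most $|b|^{1/g}$, and at least half of them are $O((|b|/\min\{|b|,\Delta_L\})^{1/g})$.

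For (3), the convexity bound gives $(z-1)\zeta_L(z) \ll D_L^{\epsilon}(1+|z|)^{O(1)}$ for $1-\epsilon \leq \operatorname{Re} z \leq 2$. Moving the integral of $\Gamma(z)\zeta_L(z)T^z$ to the line $\operatorname{Re} z = 1-\epsilon$, we see that there are $O(D_L^{\epsilon}T)$ ideals of norm at most $T$. The sum over the infinite components of the box is a product of convergent geometric series.
\end{proof}

\section{Linear subspaces} \label{subspacesec}

In this section we bound the number of subspaces of $L^N$ uniformly in $L$. We keep track of a second invariant besides the height.

\begin{constr}[Reduced coordinates] \label{reducedconstr}
Let $W \subset L^N$ have dimension $u$, and set $g=[L:\QQ]$. Let $W^{\vee}_{\cO}$ be the lattice of those $z \in W^{\vee}$ with $\|z\|_v \leq 1$ at every finite place, and set $\|z\|_{\infty} = \max_{v \mid \infty}\|z\|_v$. Choose $z_1,\ldots,z_u \in W^{\vee}_{\cO}$ successively, so that $\|z_i\|_{\infty}$ is minimal among the elements outside the $L$-span of $z_1,\ldots,z_{i-1}$. Set
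\begin{equation*}
\lambda_i = \|z_i\|_{\infty}^{-g} \qquad \text{and} \qquad P(W) = \lambda_1 \cdots \lambda_u.
\end{equation*}
The coordinate functions span $W^{\vee}$ and have norm at most $1$, so $\lambda_1 \geq \cdots \geq \lambda_u \geq 1$.
\end{constr}

Note that any basis $x_1,\ldots,x_u$ of $W^{\vee}$ satisfies $\prod_v \|x_1 \wedge \cdots \wedge x_u\|_v^{g_v} = H_L(W)^{-1}$. Over the fixed field $K$, Minkowski's second theorem (\cite[Appendix C.2]{bg}) therefore gives
\begin{equation} \label{minkeq}
P(W) \asymp H_K(W) \qquad \text{for } W \subset K^N.
\end{equation}
We will not use this comparison over a varying field.

\begin{lem} \label{smalllem}
Let $t(W)$ be the number of $z \in W^{\vee}$ with $\|z\|_v \leq 1$ for all $v$.
\begin{enumerate}
\item For a standard box $b$, there are $O(|b|^u t(W))$ elements $z \in W^{\vee}$ with $\|z\|_v \leq b_v$ for all $v$.
\item $t(W) \ll P(W)$.
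\item $t(W) \ll H_L(W) \min\{H_L(W),\Delta_L\}^{-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Sort the elements by their class modulo $W^{\vee}_{\cO}$, and cover the ball of radius $b_v$ at each infinite place by sets of diameter $1$. This gives $O(|b|^u)$ classes. The difference of two elements of one class is counted by $t(W)$.

(2) Any $(i-1)g+1$ vectors which are independent over $\mathbb{Z}$ span an $L$-space of dimension at least $i$. Thus the successive minima of the $\mathbb{Z}$-lattice $W^{\vee}_{\cO}$ with index greater than $(i-1)g$ are at least $\lambda_i^{-1/g}$.

(3) Choose coordinate functions $x_1,\ldots,x_u$ which form a basis of $W^{\vee}$. Let $c_{i,v} \leq 1$ be the norm of $x_i$ modulo $x_1,\ldots,x_{i-1}$, and set $m_i = \prod_v c_{i,v}^{-g_v}$. Then $m_i \geq 1$ and $\prod_i m_i = H_L(W)$. Suppose that $\sum a_i x_i$ is counted by $t(W)$. Once $a_{i+1},\ldots,a_u$ are fixed, the differences of the possible $a_i$ lie in a box of norm $2^g m_i$. Apply Lemma \ref{boxlem}(2) and use $\prod_i \min\{m_i,\Delta_L\} \geq \min\{\prod_i m_i,\Delta_L\}$.
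\end{proof}

We now count subspaces by adding one coordinate at a time, as \cite{schmidt93} does for points.

\begin{prop} \label{subspaceprop}
Suppose that $u \geq 1$ and $u+2 \leq q \leq N$. The number of $u$-dimensional subspaces $W \subset L^N$ with $K(W)=L$, $H_L(W) \leq T$ and $P(W) \leq Y$ is
\begin{equation*}
O\big( T^q \, Y^{N-q} \, \Delta_L^{-(q-1)/2+\epsilon} \big).
\end{equation*}
\end{prop}

\begin{proof}
Let $W_j \subset L^j$ be the projection of $W$ to the first $j$ coordinates. A general linear map to a space of dimension $u+1$ sends the conjugates of $W$ to distinct hyperplanes. Thus after applying one of boundedly many invertible matrices with bounded integer entries, we may suppose that $W_u = L^u$ and $K(W_{u+1})=L$. This changes $H_L(W)$ by a bounded factor, and we still have $t(W) \ll Y$ by Lemma \ref{smalllem}(1) and (2).

For $j>u$, the space $W_j$ is the graph of some $z \in W_{j-1}^{\vee}$, and
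\begin{equation*}
H_L(W_j) = H_L(W_{j-1}) \prod_{v \nmid \infty} \max\{1,\|z\|_v\}^{g_v} \prod_{v \mid \infty} (1+\|z\|_v^2)^{g_v/2}.
\end{equation*}
So $\|z\|_v \leq b_v$ for a standard box $b$ of norm $O(H_L(W_j)/H_L(W_{j-1}))$.

Let $A_j(h)$ be the number of spaces $W_j$ of height at most $h$ which arise in this way. By \eqref{deltaeq} it vanishes for $j>u$ unless $h \gg \Delta_L$. For $j=u+1$ the $u$ coordinates of $z$ lie in $b$, so Lemma \ref{boxlem} gives
\begin{equation*}
A_{u+1}(h) \ll \Delta_L^{\epsilon} \, h \, (h \Delta_L^{-1/2})^u.
\end{equation*}
Suppose that $j \geq u+2$. Projection does not increase norms, so $t(W_{j-1}) \leq t(W) \ll Y$. By Lemmas \ref{boxlem}(3) and \ref{smalllem},
\begin{equation*}
A_j(h) \ll \Delta_L^{\epsilon} \sum_{h'} A_{j-1}(2h') \, (h/h')^{u+1} \min\{h'\Delta_L^{-1/2}, Y\},
\end{equation*}
where $h'$ runs over the powers of $2$ in $[1,h]$. Use the first term of the minimum for $j \leq q$ and the second for $j>q$. In each case the sum is an increasing geometric series, since $j,q \geq u+2$. By induction $A_j(h) \ll h^j \Delta_L^{-(j-1)/2+\epsilon}$ for $j \leq q$, and each later step multiplies the bound by $Y\Delta_L^{\epsilon}$.
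\end{proof}

\section{Projections and linear sections} \label{geomsec}

This section involves no heights. Let $L$ be a number field and let $z_1,\ldots,z_u$ be coordinates on $\PP^{u-1}_L$. Set $s = u-k$ and suppose that $s \geq 2$. Let $Z \subset \PP^{u-1}_L$ be an integral subscheme of dimension $k$ and degree $d$, each of whose geometric components spans $\PP^{u-1}$. Every geometric component then has degree at least $s$. In particular $s \leq d$.

\subsection{Choosing a projection}

\begin{lem} \label{generallem}
There are bounded integers $c_{ij}$ such that the forms
\begin{equation*}
\ell_i = z_{s+i} - \sum_{j=1}^{s} c_{ij} z_j \qquad (1 \leq i \leq k)
\end{equation*}
have the following property. The linear space $\Pi_0 = \{\ell_1 = \cdots = \ell_k=0\}$ meets $Z$ in a reduced scheme $\Gamma_0$ of length $d$ which spans $\Pi_0$. Furthermore $z_1z_2$ vanishes nowhere on $\Gamma_0$, and $z_2/z_1$ takes distinct values at its geometric points.
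\end{lem}

\begin{proof}
The $c_{ij}$ are coordinates on an open subset of the Grassmannian. All the conditions but the last are standard properties of a general linear section. For the last, note that $z_2/z_1$ is non-constant on every geometric component. The pairs of distinct points of $Z$ at which it takes the same value thus form a family of dimension less than $2k$, while containing a given pair imposes $2k$ conditions on $\Pi_0$.

The pairs $(Z,(c_{ij}))$ for which the statement fails form a constructible subset of the product of a Chow variety and an affine space. Its fiber over $Z$ is not dense, so it lies in a hypersurface of bounded degree.
\end{proof}

\begin{constr}[Hypersurface model] \label{projconstr}
The forms $z_1,z_2,\ell_1,\ldots,\ell_k$ have no common zero on $Z$, so they define a finite morphism $\pi: Z \to \PP^{k+1}$. The cycle $\pi_*Z$ is a hypersurface $X = \{f=0\}$ of degree $d$. The binary form
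\begin{equation*}
f_0(z_1,z_2) = f(z_1,z_2,0,\ldots,0)
\end{equation*}
defines $\pi_*\Gamma_0$. It is therefore separable, and its coefficients of $z_1^d$ and $z_2^d$ are non-zero. It follows that $X$ is reduced and that $Z \to X$ is birational. We scale $f$ so that the coefficient of $z_2^d$ is $1$. Since the geometric components of $Z$ are not linear, $f$ contains a monomial involving some $\ell_i$.

For an integer $c$ and $1 \leq j \leq k$, let $\Pi_j$ be the linear space defined by $\ell_j = cz_2$ and $\ell_i=0$ for $i \neq j$. Let $f_j(z_1,z_2)$ be the result of making these substitutions in $f$, and set $\Gamma_j = Z \cap \Pi_j$. Since $f_j=f_0$ when $c=0$, we can choose a bounded $c \neq 0$ so that every $f_j$ is separable with a non-zero coefficient of $z_2^d$. Its coefficient of $z_1^d$ is that of $f_0$.

For $0 \leq j \leq k$, the hypersurface $X$ is smooth along $\pi(\Gamma_j)$, so $Z \to X$ is an isomorphism there. We identify $\Gamma_j$ with $\{f_j=0\}$ and with its preimage in the normalization $\widetilde{X}$ of $X$. Note that $z_1z_2$ vanishes nowhere on $\Gamma_j$.
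\end{constr}

\subsection{The image of the projection}

\begin{lem} \label{codimlem}
Consider the affine space of forms of degree $d$ in $z_1,z_2,\ell_1,\ldots,\ell_k$ whose coefficient of $z_2^d$ is $1$. It has a closed subset $\Sigma$, depending only on $k,d,s$, which contains $f$ and has codimension at least
\begin{equation*}
\gamma = \frac{k(s-2)(d-1)}{2}.
\end{equation*}
\end{lem}

\begin{proof}
We work over $\CC$. For $1 \leq j \leq k$, let $Z_j$ be the reduced curve cut out on $Z$ by the $\ell_i$ with $i \neq j$. It has $\Gamma_0$ as a hyperplane section. The Hilbert function of $\Gamma_0$ equals $s$ in degree $1$ and increases strictly until it reaches $d$. Since $h_{Z_j}(i) - h_{Z_j}(i-1) \geq h_{\Gamma_0}(i)$, the normalization of $Z_j$ satisfies
\begin{equation} \label{chieq}
\chi(\cO_{\widetilde{Z}_j}) \geq \chi(\cO_{Z_j}) \geq 1 - \sum_{i \geq 1} (d - h_{\Gamma_0}(i)) \geq 1 - \binom{d-s+1}{2}.
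\end{equation}
Setting $\ell_i=0$ in $f$ for $i \neq j$ gives a reduced plane curve of degree $d$. It is the birational image of $Z_j$, so its normalization is $\widetilde{Z}_j$.

We use the following classical bound from \cite{ac}; see also \cite[Section 2]{ds}. Consider an irreducible family of distinct reduced plane curves of degree $d$, and let $\widetilde{C}$ be the normalization of a general member. The tangent space to the family injects into the space of sections of the normal sheaf of $\widetilde{C} \to \PP^2$ modulo torsion, and hence into $H^0(\omega_{\widetilde{C}}(3))$. If all the curves meet a line transversally in the same $d$ points, these sections vanish at the $d$ points. The dimension of the family is then at most $h^0(\omega_{\widetilde{C}}(2)) = 2d - \chi(\cO_{\widetilde{C}})$.

Fix a separable form $f_0$. The ternary forms restricting to $f_0$ make up an affine space of dimension $\binom{d+1}{2}$. Those whose normalization satisfies \eqref{chieq} form a constructible subset of codimension at least
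\begin{equation*}
\binom{d+1}{2} - 2d + 1 - \binom{d-s+1}{2} = \frac{(s-2)(2d-s-1)}{2} \geq \frac{(s-2)(d-1)}{2}.
\end{equation*}
Apart from $f_0$, the $k$ plane curves involve disjoint sets of coefficients of $f$, so these codimensions add. We take $\Sigma$ to be the closure of the set of forms with $f_0$ separable which satisfy all $k$ conditions.
\end{proof}

\subsection{The fibers of the projection}

The subvariety $Z$ is determined by $X$ together with the sections $z_3,\ldots,z_s \in H^0(\widetilde{X},\cO(1))$. These are nearly determined by their values on $\Gamma_0$. The proof iterates the restriction argument of \cite[Lemma 4.4]{lehmann}.

\begin{lem} \label{kernellem}
The ring $E = H^0(\widetilde{X},\cO)$ is a field with $[E:L] \leq d/s$. The kernel of $H^0(\widetilde{X},\cO(1)) \to H^0(\Gamma_0,\cO(1))$ is $E\ell_1 \oplus \cdots \oplus E\ell_k$.
\end{lem}

\begin{proof}
The scheme $\widetilde{X}$ is integral, and $[E:L]$ is the number of its geometric components. For the second claim we may pass to $\overline{K}$ and to one component $X_0$. Choose a general basis of the span of the $\ell_i$, and let $X_i \subset X_0$ be the zero scheme of its first $i$ elements. Then $X_k = \Gamma_0 \cap X_0$. Each $X_i$ is smooth along $\Gamma_0$ by transversality and is normal elsewhere by Bertini's theorem. For $0<i<k$ it is connected, being an ample divisor in a connected normal variety of dimension at least $2$. The sequences
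\begin{equation*}
0 \to \cO_{X_i} \to \cO_{X_i}(1) \to \cO_{X_{i+1}}(1) \to 0 \qquad (0 \leq i < k)
\end{equation*}
show that the kernel on $X_0$ has dimension at most $k$. It contains the $\ell_i$, which are independent by transversality.
\end{proof}

\section{Subvarieties with a fixed span} \label{spansec}

Let $W \subset L^N$ have dimension $u \geq k+2$. Let $\cZ(W,d,B)$ be the set of integral subschemes $Z \subset \PP(W)$ over $L$, of dimension $k$ and degree $d$, such that $H_L(Z) \leq B$ and every geometric component of $Z$ spans $\PP(W)$. This section proves our main estimate.

\begin{thrm} \label{spanthrm}
Suppose that $\cZ(W,d,B)$ is non-empty, and set $P = P(W)$. Then $u \leq d+k$, $H_L(W) \ll B$ and $P \ll B^{1-\delta}$. Furthermore
\begin{equation*}
\# \cZ(W,d,B) \ll \begin{cases}
D_L^{\epsilon} \, B^{\rho} P^{-\rho-\delta} & \text{if } u = k+2, \\
D_L^{\epsilon} \, B^{\rho-\delta} P^{-\rho} & \text{if } u \geq k+3.
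\end{cases}
\end{equation*}
\end{thrm}

We apply Section \ref{geomsec} to the reduced coordinates $z_1,\ldots,z_u$ of Construction \ref{reducedconstr}. There are boundedly many choices for the integers $c_{ij}$ and $c$, and for the exponent $\alpha'$ of a monomial of $f$ which involves some $\ell_i$. So we fix these data and count only the $Z$ for which they are valid.

Give the variables $z_1,z_2,\ell_1,\ldots,\ell_k$ the weights
\begin{equation*}
(\omega_1,\ldots,\omega_{k+2}) = (\lambda_1,\lambda_2,\lambda_{s+1},\ldots,\lambda_u).
\end{equation*}
Set $\iota_v = 1/[L:\QQ]$ for infinite $v$ and $\iota_v=0$ for finite $v$. Since the $\lambda_i$ decrease, the variable of weight $\omega_i$ has norm $\ll_v \omega_i^{-\iota_v}$. Let $f_{\alpha}$ be the coefficient of $f$ with exponent $\alpha = (\alpha_1,\ldots,\alpha_{k+2})$, and define
\begin{equation*}
\Lambda_{\alpha} = \prod_{i=1}^{k+2} \omega_i^{\,d-\alpha_i}, \qquad Q = \lambda_{s+1}\cdots\lambda_u, \qquad T_i = \frac{B}{(\lambda_i Q)^d}.
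\end{equation*}
For the monomial $z_2^d$ the value of $\Lambda_{\alpha}$ is $\Lambda_0 := (\lambda_1Q)^d$.

\subsection{Height estimates}

For a $(k+1)\times(k+2)$ matrix $U$, let $\mu(U)$ be its vector of signed maximal minors. Let $x$ be the column vector $(z_1,z_2,\ell_1,\ldots,\ell_k)$. If $\Phi$ is a Chow form of $Z$, then $\Phi(Ux)$ is a Chow form of $\pi_*Z$. We scale $\Phi$ so that
\begin{equation} \label{choweq}
\Phi(Ux) = f(\mu(U)).
\end{equation}

\begin{lem} \label{coefflem}
Let $Z \in \cZ(W,d,B)$.
\begin{enumerate}
\item If $f_{\alpha} \neq 0$ then $\Lambda_{\alpha} \ll B$. In particular $\Lambda_0 \ll B$ and $\Lambda_{\alpha'} \ll B$.
\item There is a standard box $b = b(Z)$ with $|b| \ll B/\Lambda_0$, such that $b_v = M_v(\Phi)$ for finite $v$ and $|f_{\alpha}|_v \ll_v b_v (\Lambda_0/\Lambda_{\alpha})^{\iota_v}$ for all $\alpha$ and $v$.
\item $H_L(W) \ll B$.
\end{enumerate}
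\end{lem}

\begin{proof}
Multiply the $i$th entry of $x$ by $\omega_i^{\iota_v}$ and apply Lemma \ref{substlem} to \eqref{choweq}. This gives
\begin{equation*}
|f_{\alpha}|_v \, \Lambda_{\alpha}^{\iota_v} \ll_v M_v(\Phi),
\end{equation*}
and (1) follows from the product formula. The coefficient of $z_2^d$ shows that $1 \ll_v M_v(\Phi)\Lambda_0^{-\iota_v}$. We obtain $b$ from the numbers $M_v(\Phi)\Lambda_0^{-\iota_v}$ by rounding up at the infinite places.

For (3), set $\theta = \prod_v \|\ell_1 \wedge \cdots \wedge \ell_k\|_v^{g_v}$. Then $\theta \ll 1$ and $H_L(\Pi_0) = \theta H_L(W)$. The polynomial $\Phi(\xi_0,\ell_1,\ldots,\ell_k)$ is a Chow form of $\Gamma_0$. At each place, express the $\ell_i$ in an orthonormal basis of their span and apply Lemma \ref{substlem}. We find that $H_L(\Gamma_0) \ll \theta^d H_L(Z)$. Since $\Gamma_0$ spans $\Pi_0$, Hadamard's inequality gives $H_L(\Pi_0) \leq H_L(\Gamma_0)$. Thus $H_L(W) \ll \theta^{d-1}B \ll B$.
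\end{proof}

\subsection{Counting lifts}

Set $y_i = z_i/z_1$. The point of the next lemma is that the box $b(Z)$ nearly determines the denominators of the $y_i$ on every $\Gamma_j$.

\begin{lem} \label{valuelem}
Fix $0 \leq j \leq k$, the box $b$ and the form $f_j$. The subvarieties $Z$ with these data can be divided into $O(B^{\epsilon})$ classes with the following property. Within one class, for each closed point $p \in \Gamma_j$ and each $3 \leq i \leq s$, the value $y_i(p)$ lies in a fixed box of $L(p)$ of norm $T_{i,p} \geq 1$, and $\prod_p T_{i,p} \ll T_i$.
\end{lem}

\begin{proof}
For a place $w$ of $L(p)$ above $v$, set
\begin{equation*}
\beta_w(p) = \max_{1 \leq i \leq s} |y_i(p)|_w (\lambda_i/\lambda_1)^{\iota_v},
\end{equation*}
rounded up to a power of $2$ if $w$ is infinite. Since $y_1=1$, this defines a standard box $\beta(p)$. It determines a box containing $y_i(p)$, of norm $T_{i,p} = |\beta(p)| (\lambda_1/\lambda_i)^{\deg p}$. We must show that $\prod_p |\beta(p)| \ll B/\Lambda_0$ and that there are $O(B^{\epsilon})$ possibilities for the $\beta(p)$.

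Let $a \neq 0$ be the coefficient of $z_2^d$ in $f_j$. Let $\ell_1',\ldots,\ell_k'$ be the equations of $\Pi_j$, obtained for $j \geq 1$ by replacing $\ell_j$ with $\ell_j - cz_2$. They satisfy the same norm bounds as the $\ell_i$. By \eqref{choweq} we have $\Phi(z_1,\ell_1',\ldots,\ell_k') = \pm a$, so
\begin{equation*}
\Phi\Big( \sum_{i=1}^s t_iz_i, \ell_1',\ldots,\ell_k' \Big) = \pm a \prod_{\bar{p} \in \Gamma_j(\overline{K})} \Big( \sum_{i=1}^s t_i \, y_i(\bar{p}) \Big).
\end{equation*}
Multiply $z_i$ by $\lambda_i^{\iota_v}$ and $\ell_i'$ by $\lambda_{s+i}^{\iota_v}$. Lemma \ref{substlem}, together with the lemmas of Gauss and Gelfond (\cite[Section 1.6]{bg}), gives
\begin{equation} \label{localeq}
|a|_v \, \Lambda_0^{\iota_v} \prod_p \prod_{w \mid v} \beta_w(p)^{[L(p)_w:L_v]} \ll_v M_v(\Phi).
\end{equation}
The first claim follows from the product formula.

At the finite places, \eqref{localeq} shows that $m = \prod_{v \nmid \infty} (b_v/|a|_v)^{g_v}$ is a positive integer, and that it is divisible by the norm of the ideal attached to $\beta(p)$. This integer depends only on $b$ and $f_j$. We have $m \ll B$, because $|a|_v \ll M_v(\Phi)$ at the infinite places. By the divisor bound there are $O(B^{\epsilon})$ choices for the ideal. Since $|\beta(p)| \ll B$, there are $O(\log B)$ choices for each infinite component.
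\end{proof}

\begin{cor} \label{liftcor}
Suppose that $s \geq 3$, and set $\kappa = 1+k/3$. The number of $Z$ with given $b$ and $f$ is $O(B^{\epsilon} \prod_{i=3}^s T_i^{\kappa})$.
\end{cor}

\begin{proof}
For each $j$ fix one of the classes of Lemma \ref{valuelem}. It suffices to show that there are then $O(T_i^{\kappa})$ possibilities for the section $z_i \in H^0(\widetilde{X},\cO(1))$.

By Lemma \ref{boxlem}(1) there are $O(T_i)$ possibilities for $y_i|_{\Gamma_0}$. Fix one of them. By Lemma \ref{kernellem} we can write $z_i = z + \sum_j a_j\ell_j$, where $z$ is fixed and $a_j \in E$. For $j \geq 1$, choose a closed point $p \in \Gamma_j$ which minimizes $T_{i,p}^{1/\deg p}$. The degrees of the points add up to $d$, so this minimum is $O(T_i^{1/d})$. The field $E$ embeds in $L(p)$, and
\begin{equation*}
y_i(p) = (z/z_1)(p) + c \, y_2(p) \, a_j.
\end{equation*}
Since $c\,y_2(p) \neq 0$, the value $y_i(p)$ determines $a_j$. It lies in a fixed coset of $y_2(p)E$, and $[E:L] \leq d/3$. By Lemma \ref{boxlem}(1) there are $O(T_{i,p}^{[E:L]/\deg p}) = O(T_i^{1/3})$ possibilities for $a_j$.
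\end{proof}

\subsection{Comparing the weights}

The dependence on $W$ comes down to an inequality between the $\lambda_i$. We keep the notation $\kappa = 1+k/3$ when $s=2$.

\begin{lem} \label{weightlem}
There is an $\eta \in (0,1)$, depending only on $k$ and $d$, such that
\begin{equation*}
R = \Lambda_0^{1-\eta}\Lambda_{\alpha'}^{\eta} \qquad \text{and} \qquad G = \prod_{\alpha} \min\{\Lambda_{\alpha},R\} \cdot \prod_{i=3}^s \left( \frac{(\lambda_iQ)^d}{R} \right)^{\kappa}
\end{equation*}
satisfy $P^{1+\delta} \leq R \leq P^d$ and $G \geq P^{\rho+\delta}$. Here $\alpha$ runs over the $\rho$ exponents of degree $d$.
\end{lem}

\begin{proof}
Every $\Lambda_{\alpha}$ is at most $P^d$, so $R$ is too. As functions of the $\log\lambda_i$, the quantities $\log P$ and $\log R$ are linear, while $\log G$ is concave and homogeneous. The cone $\log\lambda_1 \geq \cdots \geq \log\lambda_u \geq 0$ is generated by the vectors whose first $j$ entries are $1$ and whose other entries are $0$. So it suffices to show that $\log R > j$ and $\log G > \rho j$ at the $j$th generator. Note that
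\begin{equation*}
\rho \geq d(k+1) \geq \tfrac{3}{2} \kappa d.
\end{equation*}

Suppose that $j=1$. When $\eta=0$ we have $\log R = d$ and $\log\Lambda_{\alpha} = d-\alpha_1$, so
\begin{equation*}
\log G = \frac{k+1}{k+2}\,\rho d - \kappa d(s-2) \geq \tfrac{2}{3}\rho d - \tfrac{2}{3}\rho(d-2) > \rho.
\end{equation*}
Suppose that $j>s$. When $\eta=0$ we have $\log R = d(j-s+1) > j$, every $\Lambda_{\alpha}$ is at least $R$, and $(\lambda_iQ)^d = R$ for $i \leq s$. Thus $\log G = \rho \log R > \rho j$. In both cases the strict inequalities persist for small $\eta>0$.

Finally suppose that $2 \leq j \leq s$ and $0<\eta \leq 1/d$. Then $\log\Lambda_{\alpha} - d$ is the degree of the monomial in the $\ell_i$. Let $a \in [1,d]$ be this degree for $\alpha'$. We have $\log R = d+\eta a > j$. Exactly $d+1$ monomials do not involve the $\ell_i$, so
\begin{equation*}
\log G - \rho j = \big( \rho(d-j) - \kappa d(s-j) \big) + \eta a \big( \rho - d - 1 - \kappa(s-2) \big).
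\end{equation*}
The first term is non-negative because $s \leq d$. The second is positive because $\rho-d-1 \geq k\binom{d+1}{2} \geq \kappa d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spanthrm}:]
We have seen that $s \leq d$ and $H_L(W) \ll B$. Lemma \ref{coefflem}(1) gives $R \ll B$, so $P \ll B^{1-\delta}$ by Lemma \ref{weightlem}.

We first count the pairs $(b,f)$. There are $O(D_L^{\epsilon}B/\Lambda_0)$ choices for $b$. Given $b$, Lemma \ref{coefflem}(2) confines each of the $\rho-1$ free coefficients $f_{\alpha}$ to a box of norm $O(B/\Lambda_{\alpha})$. Thus $f_{\alpha}$ lies in a set $S_{\alpha}$ of size $O(B/\min\{\Lambda_{\alpha},R\})$, and we may enlarge $S_{\alpha}$ to have at least $m = \lceil B/R \rceil$ elements. By the Schwartz--Zippel bound, the variety $\Sigma$ of Lemma \ref{codimlem} contains $O(m^{\dim\Sigma})$ points of any product of sets of size $m$. Covering $\prod_{\alpha} S_{\alpha}$ by such products, we see that the number of pairs $(b,f)$ is
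\begin{equation} \label{paireq}
\ll D_L^{\epsilon} \, (B/R)^{-\gamma} \prod_{\alpha} \frac{B}{\min\{\Lambda_{\alpha},R\}}.
\end{equation}
If $s=2$ then $f$ determines $Z$ and $\gamma=0$. The bound \eqref{paireq} equals $D_L^{\epsilon}B^{\rho}/G$, and we conclude by Lemma \ref{weightlem}.

Now suppose that $s \geq 3$, so that $d \geq 3$. By \eqref{paireq} and Corollary \ref{liftcor}, the number of $Z$ is
\begin{equation*}
\ll D_L^{\epsilon} \, B^{\rho+\epsilon} \, G^{-1} (B/R)^{-\sigma}, \qquad \text{where } \sigma = (s-2)\left( \frac{k(d-1)}{2} - \kappa \right).
\end{equation*}
Unless $k=1$ and $d=3$, we have $\sigma>0$. Since $B/R \gg 1$, we may replace $\sigma$ by a smaller positive number, chosen so that $R^{\sigma} \leq P^{d\sigma} \leq GP^{-\rho}$. This gives the bound $D_L^{\epsilon}B^{\rho-\sigma+\epsilon}P^{-\rho}$, as required.

It remains to treat $k=1$ and $d=s=3$. Then $\rho=10$ and $Z$ is a twisted cubic. The schemes $\Gamma_0$ and $\Gamma_1$ are disjoint, since $z_2$ does not vanish on them, and a twisted cubic is determined by any six of its points. Thus $Z$ is determined by $f_0$, $f_1$ and the values of $y_3$ on $\Gamma_0$ and $\Gamma_1$.

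Set $C_i = \lambda_1^{3-i}\lambda_2^i\lambda_4^3$, so that $C_i \leq C_0 = \Lambda_0 \ll B$. Every exponent with $\alpha_1=i$ has $\Lambda_{\alpha} \geq C_i$. Given $b$, the coefficient of $z_1^iz_2^{3-i}$ in $f_0$ or in $f_1$ therefore has $O(B/C_i)$ possible values. We must choose $b$, the coefficients of $f_0$ with $i=1,2,3$, and the coefficients of $f_1$ with $i=0,1,2$. By Lemma \ref{valuelem}, the number of $Z$ is
\begin{equation*}
\ll (D_LB)^{\epsilon} \frac{B^7 \, T_3^2}{C_0^2C_1^2C_2^2C_3} = (D_LB)^{\epsilon} \frac{B^9}{\lambda_1^{12}\lambda_2^9\lambda_3^6\lambda_4^{27}} \leq (D_LB)^{\epsilon} \left( \frac{B}{P} \right)^9.
\end{equation*}
Since $P \ll B^{1-\delta}$, this is $O(D_L^{\epsilon}B^{10-\delta}P^{-10})$.
\end{proof}

\section{The counting function} \label{countsec}

Write $\cN = \cN_{\lin} + \cN_{\hyp} + \cN'$. Here $\cN_{\lin}$ counts the subvarieties whose geometric components are $k$-planes, $\cN_{\hyp}$ counts the other subvarieties which lie in a $(k+1)$-plane, and $\cN'$ counts the rest.

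\subsection{Unions of linear spaces}

\begin{prop} \label{linprop}
If $n+1<\rho$ then $\cN_{\lin}(B) \ll B^{\rho-1+\epsilon}$. If $n+1 \geq \rho$ then $\cN_{\lin}(B) \sim c_{\lin}B^{n+1}$, where $c_{\lin}$ is the convergent sum
\begin{equation} \label{clin}
c_{\lin} = \frac{1}{d} \sum_{\substack{L \subset \overline{K} \\ [L:K]=d}} a_L(n,k).
\end{equation}
\end{prop}

\begin{proof}
Each subvariety $Z$ counted by $\cN_{\lin}$ has $d$ geometric components $\PP(W)$. Each of these has a field of definition $L$ of degree $d$ over $K$, and $H_L(W) = H_K(Z)$. Conversely, every such $W$ arises from a unique $Z$.

Set $N = \max\{n+1,\rho-1\}$, so that $N \geq k+3$, and embed $\PP^n$ in $\PP^{N-1}$. By Proposition \ref{subspaceprop} with $q=N$, a field $L$ contributes $O(B^N\Delta_L^{-(N-1)/2+\epsilon})$ subspaces. By \eqref{deltaeq} it contributes nothing unless $\Delta_L \ll B$. Since $\rho \geq \binom{d+2}{2}$, we have $(\rho-2)/2 \geq \nu(d)$ for every $d \geq 2$. When $N=\rho-1$, Lemma \ref{fieldlem} now gives the first claim.

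When $n+1 \geq \rho$ we have $(N-1)/2 > \nu(d)$, so the sum of our bounds over all $L$ converges. For fixed $L$, the subspaces defined over a proper subfield number $O_L(B^{N/2})$. Thus the contribution of $L$ is asymptotic to $a_LB^N$ by \eqref{thundereq}, and we conclude by dominated convergence.
\end{proof}

\subsection{Hypersurfaces in linear spaces}

For a complex form $f$ of degree $d$ in $x_0,\ldots,x_{k+1}$, set
\begin{equation*}
\log m(f) = \int \log \frac{|f(x)|}{|x_0|^d},
\end{equation*}
where we integrate against the invariant probability measure on the unit sphere of $\CC^{k+2}$. Let $V_{\mathbb{R}}$ and $V_{\CC}$ be the volumes of the sets $\{m \leq 1\}$ in the coefficient spaces $\mathbb{R}^{\rho}$ and $\CC^{\rho}$. Suppose that $K$ has $r_1$ real places and $r_2$ complex places, and set
\begin{equation*}
c_0 = S_K \left( \frac{V_{\mathbb{R}}}{2^{\rho}} \right)^{r_1} \left( \frac{V_{\CC}}{\pi^{\rho}} \right)^{r_2}, \qquad \tau = \frac{k+1}{k+2}\,\rho d.
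\end{equation*}
Note that $\tau > \rho$. When $n+1 \leq \rho$ we may therefore define
\begin{equation} \label{chyp}
c_{\hyp} = c_0 \sum_{\substack{W \subset K^{n+1} \\ \dim W = k+2}} H_K(W)^{-\tau}.
\end{equation}

\begin{lem} \label{planelem}
Let $W \subset K^{n+1}$ have dimension $k+2$. The number of effective divisors of degree $d$ on $\PP(W)$ with height at most $B$ is
\begin{equation*}
c_0 H_K(W)^{-\tau}B^{\rho} + O(B^{\rho-\delta}),
\end{equation*}
uniformly in $W$. All but $O(B^{\rho-1})$ of them are geometrically integral.
\end{lem}

\begin{proof}
Choose $k+2$ coordinate functions which form a basis of $W^{\vee}$, and write the divisor as $\{f=0\}$ in these coordinates. For each place $v$, let $J_v$ be the matrix whose columns are the coordinates of an orthonormal basis of $W \otimes K_v$. Its entries have absolute value at most $1$, and $\prod_v |\det J_v|_v^{-g_v} = H_K(W)$. We can take $J_v$ to be the identity for almost all $v$. Define a linear map on forms by
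\begin{equation*}
A_v f = (\det J_v)^{-d} f \circ J_v.
\end{equation*}

The Chow form is $f(\mu(U))$, where the rows of $U$ are the restrictions of the $\xi_i$ to $W$. It equals $(A_vf)(\mu(UJ_v))$. For finite $v$, it follows that $M_v(\Phi)$ is the maximum norm of $A_vf$. For infinite $v$, the matrix $UJ_v$ is standard Gaussian, so the distribution of $\mu(UJ_v)$ is unitarily invariant and $M_v(\Phi) = m(A_vf)$. We have $\det A_v = (\det J_v)^{-\tau}$. Furthermore $A_v^{-1}$ is composition with the adjugate of $J_v$, so its norm is $\ll_v 1$.

In particular the height of the divisor is $\gg$ the height of the point $f \in \PP^{\rho-1}(K)$. The geometrically reducible forms lie in a fixed proper closed subset, and this proves the last claim.

To apply Theorem \ref{widmerthrm} we smooth $m$. Let $\|f\|$ be the Euclidean norm of the coefficients. For $0<t<1$, define $m_t$ by replacing $|f(x)|$ with $|f(x)| + t\|f\|$ in the definition of $m$. On the sphere $\|f\|=1$, the function $m_t$ is bounded above and below and has Lipschitz constant $O(1/t)$. The sublevel estimate for polynomials of bounded degree (\cite{cw}) gives an $a \in (0,1)$ such that $\int |f(x)|^{-a}$ is bounded for $\|f\|=1$. Since $\log(1+y) \ll y^a$, we obtain $m \leq m_t \leq (1+O(t^a))m$.

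Apply Theorem \ref{widmerthrm}, taking $N_v(f)$ to be the maximum norm of $A_vf$ for finite $v$ and $m_t(A_vf)$ for infinite $v$. The number of divisors is
\begin{equation*}
c_0H_K(W)^{-\tau}B^{\rho} + O\big( t^aB^{\rho} + t^{-O(1)}B^{\rho-1/[K:\QQ]} \big).
\end{equation*}
Now let $t$ be a small negative power of $B$.
\end{proof}

\begin{prop} \label{hypprop}
If $n+1>\rho$ then $\cN_{\hyp}(B) \ll B^{n+1-\delta}$. If $n+1 \leq \rho$ then $\cN_{\hyp}(B) = c_{\hyp}B^{\rho} + O(B^{\rho-\delta})$, and the same formula holds if we count only the geometrically integral subvarieties.
\end{prop}

\begin{proof}
Each subvariety counted by $\cN_{\hyp}(B)$ lies in $\cZ(W,d,B)$ for exactly one $W \subset K^{n+1}$ of dimension $k+2$. By Theorem \ref{spanthrm} and \eqref{minkeq}, this set is empty unless $H_K(W) \ll B$, and it has $O(B^{\rho}H_K(W)^{-\rho-\delta})$ elements. Thus the spaces $W$ with height in $[T,2T]$ contribute $O(B^{\rho}T^{n+1-\rho-\delta})$. Summing over powers of $2$ gives the first claim.

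Suppose that $n+1 \leq \rho$. Then the spaces of height greater than $T$ contribute $O(B^{\rho}T^{-\delta})$, both to $\cN_{\hyp}(B)$ and to $c_{\hyp}B^{\rho}$. Apply Lemma \ref{planelem} to the $O(T^{n+1})$ remaining spaces, and let $T$ be a small power of $B$.
\end{proof}

\subsection{The remaining subvarieties}

\begin{proof}[Proof of Theorem \ref{restthrm}:]
Set $N = \max\{n+1,\rho\}$ and embed $\PP^n$ in $\PP^{N-1}$. We must show that $\cN'(B) \ll B^{N-\delta}$. Let $Z$ be counted by $\cN'(B)$, and let $\PP(W)$ be the span of one of its geometric components. Set $u = \dim W$, $L = K(W)$ and $e=[L:K]$. The component is not linear, so $u \geq k+2$.

First suppose that $e=1$. Then every geometric component spans $\PP(W)$, so $Z \in \cZ(W,d,B)$, and $u \geq k+3$. By Theorem \ref{spanthrm} and \eqref{minkeq}, the number of such $Z$ is
\begin{equation*}
\ll \sum_T T^N \cdot B^{\rho-\delta}T^{-\rho} \ll B^{N-\delta}\log B,
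\end{equation*}
where $T \ll B$ runs over powers of $2$.

Now suppose that $e \geq 2$. Let $Z_1$ be the irreducible component of $Z_L$ containing the chosen geometric component. All of its geometric components span $\PP(W)$. The $e$ conjugates of $Z_1$ have distinct spans, and their sum is $Z$. Thus $Z_1$ has degree $d_1 = d/e \geq 2$, it determines $Z$, and $H_L(Z_1) = H_K(Z)$. So $Z_1 \in \cZ(W,d_1,B)$, and in particular $u \leq d_1+k$.

Set $\rho_1 = \rho(d_1)$ and $q = \max\{u+2,2e+4\}$. Since $d-d_1 \geq 2(e-1)$ and $d_1+k+1 \geq 4$, we have
\begin{equation*}
\rho - \rho_1 = \sum_{j=d_1+1}^{d} \binom{j+k}{k} > 2(e-1)(d_1+k+1) \geq q.
\end{equation*}
Hence $N - q - \rho_1 \geq 1$. Theorem \ref{spanthrm} in degree $d_1$ shows that $H_L(W) \ll B$, that $P(W) \ll B^{1-\delta}$, and that there are $O(\Delta_L^{\epsilon}(B/P(W))^{\rho_1})$ choices of $Z_1$ for each $W$. By Proposition \ref{subspaceprop}, the number of $Z$ with given $e$ and $u$ is
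\begin{align*}
& \ll \sum_L \sum_Y B^q \, Y^{N-q} \, \Delta_L^{-(q-1)/2+\epsilon} \, (B/Y)^{\rho_1} \\
& = B^N \sum_L \Delta_L^{-(q-1)/2+\epsilon} \sum_Y (Y/B)^{N-q-\rho_1},
\end{align*}
where $Y \ll B^{1-\delta}$ runs over powers of $2$. The sum over $Y$ is $O(B^{-\delta})$. The sum over $L$ converges by Lemma \ref{fieldlem}, because $(q-1)/2 > e+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthrm}:]
Add the estimates of Proposition \ref{linprop}, Proposition \ref{hypprop} and Theorem \ref{restthrm}. For the last claim, note that no subvariety counted by $\cN_{\lin}$ is geometrically integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chowthrm}:]
An effective cycle is a sum of integral subschemes, and its height is the product of their heights. By Theorem \ref{mainthrm} and \eqref{thundereq}, there are $O(B^{\max\{\rho(j),n+1\}})$ integral subschemes of degree $j$ and height at most $B$. Splitting the heights into dyadic ranges, we see that the number of cycles with exactly $r \geq 2$ summands is
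\begin{equation*}
O\big( B^{\max\{\rho(d-1),n+1\}} (\log B)^{r-1} \big).
\end{equation*}
If $n+1<\rho$ this is $O(B^{\rho-1+\epsilon})$, and the claim follows from Theorem \ref{mainthrm}.

Suppose that $n+1 \geq \rho$. The same argument shows that all but $O(B^{n+1}(\log B)^{d-2})$ of the cycles are sums of $d$ distinct $k$-planes defined over $K$. By \eqref{thundereq} and partial summation, the number of ordered $d$-tuples of $k$-planes whose heights have product at most $B$ is asymptotic to
\begin{equation*}
\frac{a_K^d \, (n+1)^{d-1}}{(d-1)!} \, B^{n+1}(\log B)^{d-1}.
\end{equation*}
Dividing by $d!$ gives the result.
\end{proof}

\begin{thebibliography}{BGS94}

\bibitem[AC81]{ac} E.~Arbarello and M.~Cornalba, \emph{Su una congettura di Petri}, Comment. Math. Helv. \textbf{56} (1981), 1--38.

\bibitem[Azc92]{azcue} P.~Azcue, \emph{On the dimension of the Chow varieties}, Ph.D. thesis, Harvard University, 1992.

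\bibitem[BG06]{bg} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem[BGS94]{bgs} J.-B.~Bost, H.~Gillet, and C.~Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. \textbf{7} (1994), 903--1027.

\bibitem[CW01]{cw} A.~Carbery and J.~Wright, \emph{Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb{R}^n$}, Math. Res. Lett. \textbf{8} (2001), 233--248.

\bibitem[DS17]{ds} T.~Dedieu and E.~Sernesi, \emph{Equigeneric and equisingular families of curves on surfaces}, Publ. Mat. \textbf{61} (2017), 175--212.

\bibitem[EH92]{eh} D.~Eisenbud and J.~Harris, \emph{The dimension of the Chow variety of curves}, Compositio Math. \textbf{83} (1992), 291--310.

\bibitem[Gao95]{gao} X.~Gao, \emph{On Northcott's theorem}, Ph.D. thesis, University of Colorado, 1995.

\bibitem[Gui17]{guignard} Q.~Guignard, \emph{Counting algebraic points of bounded height on projective spaces}, J. Number Theory \textbf{170} (2017), 103--141.

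\bibitem[Leh17]{lehmann} B.~Lehmann, \emph{Asymptotic behavior of the dimension of the Chow variety}, Adv. Math. \textbf{308} (2017), 815--835.

\bibitem[Mor04]{moriwaki} A.~Moriwaki, \emph{The number of algebraic cycles with bounded degree}, J. Math. Kyoto Univ. \textbf{44} (2004), 819--890.

\bibitem[MV07]{mv} D.~Masser and J.~D.~Vaaler, \emph{Counting algebraic numbers with large height II}, Trans. Amer. Math. Soc. \textbf{359} (2007), 427--445.

\bibitem[Phi91]{philippon} P.~Philippon, \emph{Sur des hauteurs alternatives I}, Math. Ann. \textbf{289} (1991), 255--283.

\bibitem[Sch68]{schmidt68} W.~M.~Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968), 327--339.

\bibitem[Sch79]{schanuel} S.~H.~Schanuel, \emph{Heights in number fields}, Bull. Soc. Math. France \textbf{107} (1979), 433--449.

\bibitem[Sch93]{schmidt93} W.~M.~Schmidt, \emph{Northcott's theorem on heights I. A general estimate}, Monatsh. Math. \textbf{115} (1993), 169--181.

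\bibitem[Sch95]{schmidt95} W.~M.~Schmidt, \emph{Northcott's theorem on heights II. The quadratic case}, Acta Arith. \textbf{70} (1995), 343--375.

\bibitem[Sil84]{silverman} J.~H.~Silverman, \emph{Lower bounds for height functions}, Duke Math. J. \textbf{51} (1984), 395--403.

\bibitem[Thu92]{thunder} J.~L.~Thunder, \emph{An asymptotic estimate for heights of algebraic subspaces}, Trans. Amer. Math. Soc. \textbf{331} (1992), 395--424.

\bibitem[Wid09]{widmer09} M.~Widmer, \emph{Counting points of fixed degree and bounded height}, Acta Arith. \textbf{140} (2009), 145--168; arXiv:1204.1745.

\bibitem[Wid10]{widmer10} M.~Widmer, \emph{Counting primitive points of bounded height}, Trans. Amer. Math. Soc. \textbf{362} (2010), 4793--4829.

\end{thebibliography}

\end{document}
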